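\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{enumerate}
\usepackage{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Z}{\mathbb{Z}}

\title{\bf The Core up to One Project in Participatory Budgeting:\\ Efficient Computation and an Impossibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In participatory budgeting with additive utilities, full justified representation (FJR) up to one project can be achieved in polynomial time. The core protects more groups than FJR, because their members need not share a utility target. We show that outcomes in the core up to $1+\varepsilon$ projects can be computed, for arbitrary costs, in time polynomial in the input length and $1/\varepsilon$. When costs are integers and the budget is a polynomially bounded integer, we obtain the core up to exactly one project, even at the Droop quota. The outcomes are priceable, and every feasible completion keeps the guarantee. In these results, a project is measured by the voter's most valuable one. We prove that it cannot be required to come from the group's own proposal, as it does for FJR: that version of the core can be empty, even with unit costs. Our counterexample also yields a ranked election with no Condorcet winning set of size three, which disproves a conjecture of Charikar et al.
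\end{abstract}

\section{Introduction}

In participatory budgeting (PB), the residents of a city decide which public projects to fund from a shared budget. With additive utilities, each resident reports how much each project is worth to her. An outcome is considered proportional if no group could do much better by spending its own share of the budget. Proportionality axioms differ in which groups may raise this objection.

\emph{Full justified representation (FJR)} admits a group if all its members reach a common utility target from a set of projects that the group can afford. The \emph{core} drops the common target and admits any group whose members all prefer such a set to the outcome. For additive utilities, finding an FJR outcome is strongly NP-hard \citep{Baharav2026}, and the core can be empty \citep{Fain2018}. Both axioms are therefore relaxed by the value of one project.

\citet{NeohTeh2026} compute FJR up to one project in polynomial time. Their additional project must belong to the set proposed by the group. Shortly afterwards, \citet{Becker2026} proved that approval-based committee elections always have a core outcome and that one can be found efficiently. \citet{Skowron2026a} extended the existence proof to additive utilities and arbitrary costs, obtaining the core up to one project. His rule optimizes over all sets of projects, and his additional project is the voter's most valuable one in the whole instance.

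This leaves two questions. Can the core guarantee be computed efficiently? And can its additional project be taken from the group's proposal, which would give a common strengthening of the two axioms? We give an efficient algorithm for the first question and answer the second in the negative.

\subsection{Our Contributions}

\begin{enumerate}
\item For additive utilities and arbitrary costs, we compute an outcome in the core up to $1+\varepsilon$ projects in time polynomial in the input length and $1/\varepsilon$. It is priceable at the original budget, it comes with a certificate that is easy to check, and all its feasible completions have the same core guarantee (Theorem~\ref{thm:compute}(a)).

\item For integer costs and an integer budget $B$, we remove the $\varepsilon$ in time polynomial in the input length and $B$, and we strengthen the guarantee to the Droop quota (Theorem~\ref{thm:compute}(b)). This is polynomial time for unit costs and arbitrary additive utilities. On approval utilities, it gives the exact core, and hence FJR.

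\item We prove that the core up to one \emph{proposed} project can be empty, even with unit costs and even if a further multiplicative loss of $2-\varepsilon$ is allowed (Theorem~\ref{thm:impossible}). So the common target cannot be removed from the theorem of \citet{NeohTeh2026}, and their choice of project cannot be carried over to the theorem of \citet{Skowron2026a}.

\item The impossibility rests on a new lower bound for ranked elections. We construct an election in which every pair of candidates is beaten by some candidate for more than two thirds of the voters, and one in which every triple is beaten for more than half (Theorem~\ref{thm:ranked}). The largest possible Condorcet dimension is therefore four or five.
\end{enumerate}

\paragraph{Scope of the positive results.}
For general additive utilities, the core up to one project covers more groups than FJR up to one project, but allows a larger error. Neither axiom implies the other, and the third result shows that no rule can combine the larger class of groups with the smaller error. We do not obtain the core up to exactly one project in polynomial time when the budget is exponentially large.

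\subsection{Related Work}

FJR is due to \citet{Peters2021}, and priceability to \citet{PetersSkowron2020}. \citet{Teh2026} introduces a verifiable strengthening of FJR for approval utilities, which \citet{NeohTeh2026} extend to additive utilities. \citet{Fain2018} measure additive approximations to the core in units of a voter's most valuable project. \citet{Munagala2022} obtain constant multiplicative approximations when an arbitrary project may be added. \citet{Peters2021} obtain a logarithmic approximation when the added project belongs to the proposal. Theorem~\ref{thm:impossible} gives a lower bound of two for this last notion.

Our algorithm builds directly on harmonic entropy. The objective, the payment certificate, and the use of local search with linear programming are due to \citet{Becker2026}, whose algorithm covers approval utilities and unit costs, including the Droop core. The utility-weighted objective, the cost penalty, and the bounds for adding and removing a project are due to \citet{Skowron2026a}. In a later paper, \citet{Skowron2026b} develops verifiable core axioms for additive utilities. We reprove the two bounds for a finite version of the objective. What we add is a gap between a project's cost and its payment cap, together with a removal step that is triggered by any underfunded project. These give a polynomial bound on the number of steps and full payment for every selected project.

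Condorcet winning sets were introduced by \citet{Elkind2015}. \citet{Charikar2025} show that six candidates always suffice, and \citet{Song2026} improve this to five. \citet{Charikar2025} also give elections in which every set of $k$ candidates is beaten for nearly a $2/(k+1)$ fraction of the voters. They conjecture that this is the worst case, and in particular that three candidates suffice. \citet{Zilberstein2026} confirm the $2/(k+1)$ bound for up to eight candidates. \citet{Jiang2020} prove a related lower bound of $2-\varepsilon$ for approximately stable committees. Our construction starts from the products of Condorcet cycles used in these lower bounds. Its new ingredient is a small second electorate that gives a strict gain wherever the product of cycles is tight.

\section{Preliminaries}

A PB instance has voters $N=\{1,\dots,n\}$, a set $C$ of $m$ projects with costs $\cost(c)\ge0$, and a budget $B>0$. Voter $i$ has utilities $u_i(c)\ge0$. Costs and utilities extend additively to sets, and all input numbers are rationals written in binary. An outcome $W\subseteq C$ is \emph{feasible} if $\cost(W)\le B$. A \emph{feasible completion} of $P$ is a feasible superset of $P$. The \emph{normalized cost} of $c$ is $\rho_c=n\,\cost(c)/B$, and $\rho(T)=\sum_{c\in T}\rho_c$. A group $S\subseteq N$ \emph{can afford} $T$ if $\rho(T)\le|S|$. With \emph{approval utilities}, every $u_i(c)$ is $0$ or $1$. With \emph{unit costs}, every project costs one and $B=k\le m$ is an integer.

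\begin{definition}[FJR up to one project, \citealp{NeohTeh2026}]
A feasible outcome $W$ satisfies \emph{FJR1} if the following holds whenever a nonempty group $S$ can afford $T$ and $u_i(T)\ge\beta>0$ for all $i\in S$. Some $i\in S$ has $u_i(W)\ge\beta$, or $u_i(W)+u_i(c)>\beta$ for some $c\in T\setminus W$.
\end{definition}

\begin{definition}[Core up to $\lambda$ projects]
\label{def:core}
Let $\lambda\ge1$ and $\delta_i=\max_{c\in C}u_i(c)$. A feasible outcome $W$ is in the \emph{core up to $\lambda$ projects} if, whenever a nonempty group $S$ can afford $T$, some $i\in S$ has $u_i(W)\ge u_i(T)$ or $u_i(W)+\lambda\delta_i>u_i(T)$.
\end{definition}

The case $\lambda=1$ is the axiom of \citet{Skowron2026a}. Replacing the common target $\beta$ in FJR1 by each voter's own target $u_i(T)$ gives a stronger axiom.

\begin{definition}[Core up to one proposed project]
\label{def:proposed}
A feasible outcome $W$ is in the \emph{core up to one proposed project} if, whenever a nonempty group $S$ can afford $T$, some $i\in S$ has $u_i(W)\ge u_i(T)$, or $u_i(W)+u_i(c)>u_i(T)$ for some $c\in T\setminus W$.
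\end{definition}

This axiom implies both FJR1 and the core up to one project. On approval utilities, both relaxations of the core by one project coincide with the exact core.

\begin{definition}[Priceability]
A feasible outcome $W$ is \emph{priceable} if, for some $B'\ge B$, voters with $B'/n$ each can pay exactly the cost of every project in $W$ so that two conditions hold. Each voter pays only for selected projects that she values positively. For each $c\notin W$, the voters who value $c$ positively have at most $\cost(c)$ left in total. If $B'=B$, then $W$ is priceable \emph{at the original budget}.
\end{definition}

\section{A Polynomial-Time Verifiable Certificate}
\label{sec:certificate}

Definition~\ref{def:core} is unaffected by rescaling a voter's utilities. In Sections~\ref{sec:certificate}--\ref{sec:priceability}, we therefore divide each nonzero $u_i$ by $\delta_i$, so that all utilities lie in $[0,1]$. A violation of the core up to $\lambda$ projects is then a nonempty group $S$ that can afford a set $T$ with $u_i(T)\ge u_i(W)+\lambda$ for all $i\in S$.

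The following is the payment system of \citet{Becker2026}, in the weighted form of \citet{Skowron2026a}, with an added tolerance $\eta$.

\begin{definition}[Certificate]
Let $\eta>0$ and $\kappa_c=\rho_c+\eta$. An \emph{$\eta$-certificate} for $W$ consists of reserves $r_i\ge0$ and payments $p_{ic}\ge0$, for $i\in N$ and $c\in W$, such that
\begin{align}
 r_i+\sum_{c\in W}p_{ic}&=1\quad\text{and}\quad p_{ic}\le u_i(c)\,r_i &&\text{for all }i\in N,\ c\in W,\label{eq:voter}\\
 \sum_{i\in N}p_{ic}&\le\kappa_c &&\text{for all }c\in W,\label{eq:cap}\\
 \sum_{i\in N}u_i(c)\,r_i&\le\kappa_c &&\text{for all }c\notin W.\label{eq:loser}
\end{align}
\end{definition}

All conditions are linear. A single linear program thus decides whether a given outcome has an $\eta$-certificate.

\begin{lemma}
\label{lem:certificate}
Suppose that $W$ has an $\eta$-certificate. If $\varepsilon\ge0$ and $u_i(T)\ge u_i(W)+1+\varepsilon$ for all $i\in S$, then
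\[
 \rho(T)\ge|S|\Bigl(1+\frac{\varepsilon}{m+1}\Bigr)-m\eta.
\]
\end{lemma}

\begin{proof}
Extend the payments by $p_{ic}=u_i(c)r_i$ for $c\notin W$. For $i\in S$, condition \eqref{eq:voter} gives
\[
 \sum_{c\in T}p_{ic}
 =1-r_i-\sum_{c\in W\setminus T}p_{ic}+r_iu_i(T\setminus W)
 \ge1-r_i+r_i\bigl(u_i(T)-u_i(W)\bigr)\ge1+\varepsilon r_i.
\]
It also gives $1\le(m+1)r_i$. Now sum over $i\in S$. By \eqref{eq:cap} and \eqref{eq:loser}, the total on the left is at most $\sum_{c\in T}\kappa_c\le\rho(T)+m\eta$.
\end{proof}

\section{Efficient Computation of a Certified Outcome}
\label{sec:algorithm}

In this section, the $\rho_c$ are arbitrary nonnegative rationals. Fix a rational $\eta\in(0,1]$, and let $H=\lceil3n/\eta\rceil$.

\paragraph{The objective.}
For a set $W$ and payments $p_{ic}\ge0$ with $c\in W$, let
\[
 Q_i(\tau)=\sum_{c\in W}\min\{p_{ic},\,u_i(c)\tau\}\qquad(\tau\ge0).
\]
This is what voter $i$ spends if she pays at most $\tau$ per unit of utility. The function $Q_i$ is concave and nondecreasing. For an integer $t\ge1$, let $f_i(t)$ be the unique solution $\tau$ of $t\tau+Q_i(\tau)=1$. Then $f_i(t)$ is nonincreasing in $t$, we have $0<f_i(t)\le1/t$, and
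\begin{equation}
 f_i(t)\le\tau\iff t\tau+Q_i(\tau)\ge1.
 \label{eq:test}
\end{equation}
Let $E(W)$ be the minimum of $\sum_{i\in N}\sum_{t=1}^Hf_i(t)$ over all payments satisfying \eqref{eq:cap}. Up to sign and an additive constant, this is a truncated harmonic entropy. By \eqref{eq:test}, it is the value of a linear program with $O(nmH)$ nonnegative variables: minimize $\sum_{i,t}\tau_{it}$ subject to \eqref{eq:cap} and
\[
 t\tau_{it}+\sum_{c\in W}y_{ict}\ge1,\qquad y_{ict}\le p_{ic},\qquad y_{ict}\le u_i(c)\tau_{it}.
\]

Take optimal payments, put $r_i=f_i(1)$, and lower each $p_{ic}$ to $\min\{p_{ic},u_i(c)r_i\}$. This leaves $Q_i$ unchanged on $[0,r_i]$, so the payments remain optimal and now satisfy \eqref{eq:voter}. We call $(r,p)$ an \emph{optimal pair}.

A selected project is \emph{open} if its payments total less than $\kappa_c$. In an optimal pair, every open project $c$ has $p_{ic}=u_i(c)r_i$ for all $i$. Otherwise, slightly increasing $p_{ic}$ would increase $Q_i(r_i)$, which lowers $f_i(1)$ and raises no other term of the objective.

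\paragraph{Spending the reserves.}
From an optimal pair we build larger payments $p^+$. Start with $p^+=p$ and $R_i=r_i$. While some voter $i$ has spent less than one and values an open project positively, increase $R_i$, keeping $p^+_{ic}=u_i(c)R_i$ for all open $c$. End the round when she has spent one or a project ceases to be open. There are at most $n+m$ rounds. The final payments satisfy $p^+\ge p$ and \eqref{eq:cap}, no voter spends more than one, and:
\begin{enumerate}[(S1)]
\item $p^+_{ic}\le u_i(c)R_i$ for all $i$ and $c\in W$, with equality if $c$ is open;
\item every voter who values an open project positively has spent exactly one.
\end{enumerate}

\begin{algorithm}[ht]
\caption{Local search with full payments}
\label{alg:search}
\begin{algorithmic}[1]
\State $W\gets\varnothing$
\Loop
 \State Compute an optimal pair $(r,p)$ for $W$, and the payments $p^+$
 \If{some $d\in W$ has $\sum_ip^+_{id}<\rho_d$}
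  \State $W\gets W\setminus\{d\}$
 \ElsIf{some $c\notin W$ has $\sum_iu_i(c)r_i>\kappa_c$}
  \State $W\gets W\cup\{c\}$
 \Else
  \State \Return $W$, $(r,p)$, and $p^+$
 \EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{proposition}
\label{prop:search}
Algorithm~\ref{alg:search} runs in time polynomial in the input length and $1/\eta$. It returns a set $W$ with an $\eta$-certificate. Moreover, voters with one unit each can pay exactly $\rho_c$ for every $c\in W$, paying only for projects they value positively.
\end{proposition}

Adding $c$ lowers $E$ by more than $\rho_c+\eta/2$, whereas removing $d$ raises $E$ by less than $\rho_d$. A penalty between these two amounts makes every step an improvement. Both estimates use the next lemma.

\begin{lemma}[Interpolation]
\label{lem:interpolation}
Let $Q$ be concave, $s\ge0$, and $a\ge b\ge0$, with $sa+Q(a)\ge1$ and $(s+1)b+Q(b)\ge1$. For $\theta\in[0,1]$, the point $\tau=(1-\theta)a+\theta b$ satisfies $(s+\theta)\tau+Q(\tau)\ge1$.
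\end{lemma}

\begin{proof}
Concavity gives $Q(\tau)\ge1-(1-\theta)sa-\theta(s+1)b$. Adding $(s+\theta)\tau$ to the right-hand side gives $1+\theta(1-\theta)(a-b)\ge1$.
\end{proof}

\begin{lemma}[Adding a project]
\label{lem:add}
If the algorithm adds $c$ to $W$, then $E(W\cup\{c\})\le E(W)-\rho_c-2\eta/3$.
\end{lemma}

\begin{proof}
Let $v_i=\kappa_cu_i(c)/\sum_ju_j(c)r_j$, so that $0\le v_i\le u_i(c)\le1$. Keep the payments $p$, and let voter $i$ pay $v_ir_i$ for $c$. These new payments total $\kappa_c$.

For $1\le t\le H$, put $\tau=(1-v_i)f_i(t)+v_if_i(t+1)$. As $\tau\le r_i$, the new project adds $\min\{v_ir_i,u_i(c)\tau\}\ge v_i\tau$ to $Q_i(\tau)$. Lemma~\ref{lem:interpolation} gives $t\tau+v_i\tau+Q_i(\tau)\ge1$. By \eqref{eq:test}, the new value of $f_i(t)$ is at most $\tau$. Summing over $t$ and $i$, the objective falls by at least
\[
 \sum_iv_i\bigl(f_i(1)-f_i(H+1)\bigr)\ge\kappa_c-\frac{n}{H+1}\ge\rho_c+\frac{2\eta}{3}.\qedhere
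\]
\end{proof}

\begin{lemma}[Removing a project]
\label{lem:remove}
If the algorithm removes $d$ from $W$, then $E(W\setminus\{d\})<E(W)+\rho_d$.
\end{lemma}

\begin{proof}
We use the payments $p^+$ on $W\setminus\{d\}$. Let $Q_i^+\ge Q_i$ be the spending function of $p^+$ on $W$, while $f_i$ continues to refer to $p$. If $u_i(d)=0$, no value $f_i(t)$ increases.

Suppose that $v_i=u_i(d)>0$. Project $d$ is open under $p^+$, so (S1) and (S2) give $Q_i^+(R_i)=1$ and $p^+_{id}=v_iR_i$. Define $f_i(0)=R_i\ge f_i(1)$. Then $tf_i(t)+Q_i^+(f_i(t))\ge1$ for every integer $t\ge0$.

For $1\le t\le H$, put $\tau=v_if_i(t-1)+(1-v_i)f_i(t)$. Lemma~\ref{lem:interpolation}, with $s=t-1$ and $\theta=1-v_i$, gives $t\tau+Q_i^+(\tau)-v_i\tau\ge1$. Removing $d$ lowers $Q_i^+(\tau)$ by at most $v_i\tau$, so the new value of $f_i(t)$ is at most $\tau$. Voter $i$'s part of the objective therefore rises by at most $v_i(f_i(0)-f_i(H))\le p^+_{id}$. These amounts total less than $\rho_d$.
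\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:search}]
Let $\Phi(W)=E(W)+\sum_{c\in W}(\rho_c+\eta/3)$. By Lemmas~\ref{lem:add} and~\ref{lem:remove}, each step lowers $\Phi$ by at least $\eta/3$. Since $\Phi\ge0$ and $\Phi(\varnothing)\le n(1+\ln H)$, there are at most $3n(1+\ln H)/\eta$ steps.

Each step solves a linear program whose coefficients come directly from the input, so numbers do not grow from step to step. Each of the at most $n+m$ rounds that construct $p^+$ multiplies a common denominator of the payments by an integer whose bit length is polynomial in the input length. The total time is therefore polynomial.

At termination, $(r,p)$ satisfies \eqref{eq:voter}--\eqref{eq:loser}, and $p^+$ gives every $c\in W$ at least $\rho_c$. Reduce these payments until they equal $\rho_c$. By (S1), a voter pays nothing for a project of utility zero.
\end{proof}

\section{Priceability and the Droop Quota}
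\label{sec:priceability}

We now choose $\eta$ and complete the selected set. The completion is the greedy one used by \citet{Teh2026} and \citet{NeohTeh2026}.

\begin{theorem}
\label{thm:compute}
Consider PB with nonnegative additive utilities.
\begin{enumerate}[(a)]
\item For arbitrary costs and rational $\varepsilon\in(0,1]$, one can compute a feasible outcome $P$ in time polynomial in the input length and $1/\varepsilon$, such that $P$ is priceable at the original budget and every feasible completion of $P$ is in the core up to $1+\varepsilon$ projects.
\item If the costs and $B$ are integers, one can compute a feasible priceable outcome $P$ in time polynomial in the input length and $B$, such that every feasible completion of $P$ is in the core up to one project. This holds even if a group $S$ may propose any $T$ with $\cost(T)<(B+1)|S|/n$.
\end{enumerate}
\end{theorem}

\begin{proof}
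Given $B'\ge B$, run Algorithm~\ref{alg:search} with normalized costs $\rho_c=n\,\cost(c)/B'$, and let $W$ be the returned set. Pay for $W$ as in Proposition~\ref{prop:search}. Then, while the voters who value some unselected project positively have enough money left to cover its cost, buy it with that money. Let $P\supseteq W$ be the final set. Multiplying all payments by $B'/n$ gives the conditions for priceability at budget $B'$, and $\cost(P)\le B'$. Utilities are monotone, so any violation for a superset of $P$ also satisfies the hypothesis of Lemma~\ref{lem:certificate} for $W$.

\emph{Part (a).} Take $B'=B$ and $\eta=\varepsilon/(2m(m+1))$. Then $P$ is feasible. For a violating pair $S,T$, Lemma~\ref{lem:certificate} gives
\[
 \rho(T)\ge|S|+\frac{\varepsilon}{m+1}-\frac{\varepsilon}{2(m+1)}>|S|,
\]
so $S$ cannot afford $T$, a contradiction.

\emph{Part (b).} Take $B'=B+1-1/(2n)$ and $\eta=1/(4m(B+1))$. As $\cost(P)$ is an integer below $B+1$, the outcome is feasible. For a violating pair $S,T$, Lemma~\ref{lem:certificate} with $\varepsilon=0$ gives
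\[
 n\,\cost(T)\ge B'(|S|-m\eta)\ge(B+1)|S|-\tfrac12-\tfrac14.
\]
By integrality, $n\,\cost(T)\ge(B+1)|S|$, a contradiction.
\end{proof}

For unit costs, the condition in part (b) is the strict Droop condition $|S|>n|T|/(k+1)$, and the running time is polynomial.

\section{Impossibility with a Proposed Project}
\label{sec:impossibility}

It remains to ask whether $\delta_i$ can be replaced by the value of a project in the proposal. The answer is negative, regardless of running time.

\begin{theorem}
\label{thm:impossible}
For every $\varepsilon\in(0,1]$, there is a PB instance with additive utilities and unit costs in which every feasible outcome $W$ has the following property. Some nonempty group $S$ can afford a set $T$ of two projects, disjoint from $W$, with
\[
 u_i(T)>(2-\varepsilon)\,u_i(W\cup\{c\})\qquad\text{for all }i\in S\text{ and }c\in T.
\]
In particular, the core up to one proposed project can be empty.
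\end{theorem}

We derive this from a result on ranked elections, in which every voter has a strict ranking of finitely many candidates. Call an election \emph{$(k,\theta)$-unstable} if, for every set $W$ of at most $k$ candidates, there is a candidate that more than a $\theta$ fraction of the voters rank above every member of $W$.

\begin{theorem}
\label{thm:ranked}
There are $(k,\theta)$-unstable elections for each of the following parameters:
\begin{enumerate}[(a)]
\item $k=2$ and $\theta=2/3$;
\item $k=50\,000$ and $\theta=2/k$;
\item $k=3$ and $\theta=1/2$.
\end{enumerate}
\end{theorem}

Part (c) says that a Condorcet winning set of size three need not exist. It is not needed for Theorem~\ref{thm:impossible} and is proved in Appendix~\ref{app:three}.

\begin{proof}[Proof of Theorem~\ref{thm:impossible}]
Take the election from part (b), and let $B=k$. Create two unit-cost projects for each candidate. If a candidate is $j$th from the bottom of voter $i$'s ranking, give both of its projects utility $M^j$ for that voter. Here $M>1$ is an integer with $(2-\varepsilon)(1+k/M)<2$.

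A feasible $W$ involves at most $k$ candidates. Hence a group $S$ of more than $2n/k$ voters ranks some candidate above all of them. Let $T$ consist of this candidate's two projects. Then $T\cap W=\varnothing$, and $\rho(T)=2n/k<|S|$. For $i\in S$ and $c\in T$, we have $u_i(T)=2u_i(c)$ and $u_i(W\cup\{c\})\le(1+k/M)u_i(c)$.
\end{proof}

With part (a), the same argument shows that the Droop version of Definition~\ref{def:proposed} fails already for $k=2$.

\subsection{Profiles with Ties}

A \emph{profile} $\mathcal P$ has a finite nonempty set of candidates and a finite set of voters with positive rational weights summing to one. Each candidate $f$ has a \emph{score} $f(v)$ at each voter $v$, taken from a totally ordered set. Higher scores are better, and ties are allowed.

A candidate $h$ \emph{covers} a list $f_1,\dots,f_j$ at $v$ if $h(v)\ge f_a(v)$ for all $a$, with equality for at most one index $a$. Lists may contain repetitions. Define
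\[
 \alpha_j(\mathcal P)=\min_{f_1,\dots,f_j}\ \max_h\ \bigl(\text{weight of the voters at which $h$ covers }f_1,\dots,f_j\bigr).
\]
Note that $\alpha_0(\mathcal P)=\alpha_1(\mathcal P)=1$.

The \emph{cycle} $\mathcal K_q$ has candidate set $\Z_q$ and equally weighted voters $\Z_q$. Candidate $c$ has score $(v-c)\bmod q\in\{0,\dots,q-1\}$ at voter $v$. Thus $c-1$ is strictly above $c$ at all but one voter. It follows that $\alpha_2(\mathcal K_3)\ge2/3$: the list $c,c$ is covered by $c-1$ at two voters, and the list $c,c+1$ is covered by $c$ at two voters.

The \emph{composition} $\mathcal P[\mathcal G]$ uses $\mathcal G$ to break ties in $\mathcal P$, separately for each voter of $\mathcal P$. Its voters are pairs $(v,w)$ of a voter of $\mathcal P$ and a voter of $\mathcal G$, with product weights. Its candidates are all pairs $(f,\varphi)$, where $f$ is a candidate of $\mathcal P$ and $\varphi$ maps the voters of $\mathcal P$ to candidates of $\mathcal G$. The score of $(f,\varphi)$ at $(v,w)$ is the pair $(f(v),\varphi(v)(w))$, ordered lexicographically.

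Given $h$ and a list $f_1,\dots,f_j$ in $\mathcal P$, define the \emph{yield} of a voter $v$ as follows. It is zero if $h(v)<f_a(v)$ for some $a$. Otherwise it is $\alpha_t(\mathcal G)$, where $t$ is the number of indices $a$ with $f_a(v)=h(v)$.

\begin{lemma}[Composition]
\label{lem:composition}
For every list $(f_1,\varphi_1),\dots,(f_j,\varphi_j)$ in $\mathcal P[\mathcal G]$ and every candidate $h$ of $\mathcal P$, some candidate $(h,\varphi)$ covers the list at a set of voters whose weight is at least the weighted average yield.
\end{lemma}

\begin{proof}
Consider a voter $v$ with $h(v)\ge f_a(v)$ for all $a$. Entries with $f_a(v)<h(v)$ are strictly below $(h,\varphi)$ at every $(v,w)$. For the $t$ other entries, choose $\varphi(v)$ to cover the list of their candidates $\varphi_a(v)$ at weight at least $\alpha_t(\mathcal G)$. These choices can be made independently for different $v$.
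\end{proof}

\begin{lemma}[Removing ties]
\label{lem:strict}
If $\alpha_k(\mathcal P)>\theta$, then a $(k,\theta)$-unstable election exists.
\end{lemma}

\begin{proof}
Choose $q$ with $(1-1/q)\alpha_k(\mathcal P)>\theta$. Given a list $(f_1,\varphi_1),\dots,(f_k,\varphi_k)$ in $\mathcal P[\mathcal K_q]$, let $h$ cover $f_1,\dots,f_k$ at weight at least $\alpha_k(\mathcal P)$. At a covered voter $v$, at most one entry $f_a$ ties with $h$. If there is one, set $\varphi(v)=\varphi_a(v)-1$. Choose the other values of $\varphi$ arbitrarily. Then $(h,\varphi)$ is strictly above the whole list at weight at least $(1-1/q)\alpha_k(\mathcal P)$.

Break the remaining ties arbitrarily, and replace each weighted voter by a proportional number of copies. A set of at most $k$ candidates can be padded to a list of length $k$, so this election is $(k,\theta)$-unstable.
\end{proof}

\subsection{Covering Every Pair at More Than Two Thirds}

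\begin{proposition}
\label{prop:pairs}
There is a profile $\mathcal E$ with $\alpha_2(\mathcal E)\ge\frac23+\frac1{22680}$.
\end{proposition}

We first explain the source of the gain. Suppose that ties are broken by $\mathcal K_3$, and that each candidate has the top score everywhere except on a \emph{low set} of weight $d$. Consider two candidates with disjoint low sets, and a challenger whose low set avoids both. Relative to $2/3$, the challenger gains $1/3$ on weight $2d$ and loses $2/3$ on weight $d$, which balances exactly. If the two low sets overlap, and the challenger can cover the overlap while being low there, it gains strictly. The task is to build a finite family in which every challenger again has such overlaps with the other candidates.

\paragraph{The main profile.}
A \emph{cell} is a pair $(r,s)\in\Z_3\times\Z_4$, and $r$ is its \emph{row}. The profile $\mathcal M$ has the cells as candidates and equally weighted voters $(v,w)\in\Z_3\times\Z_4$. The score of $(r,s)$ is $((v-r)\bmod3,\ (w-s)\bmod4)$, ordered lexicographically. The basic property of cycles gives three facts.
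\begin{enumerate}[(M1)]
\item Two copies of $(r,s)$ are covered by $(r,s-1)$ at weight $3/4$.
\item A cell in row $r$ and a cell in row $r+1$ are covered by the first of them at weight $2/3$.
\item Two cells in row $r+1$ are covered by any cell in row $r$ at weight $2/3$.
\end{enumerate}

\paragraph{The auxiliary profile.}
Place three \emph{names} in each cell, giving $36$ names. The voters of the profile $\mathcal A$ are the unordered pairs of names from different cells. Before normalization, a pair has weight $1$ if its names lie in different rows and weight $2$ if they lie in the same row. The pairs containing a given name have total weight $24\cdot1+9\cdot2=42$. All voters together have weight $36\cdot42/2=756$.

A candidate of $\mathcal A$ is a pair $f=(x,\tau)$ of a name $x$ and a voter $\tau$, called its \emph{token}. The cell $(r,s)$ of $x$ is also called the cell of $f$. We allow exactly the following tokens:
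\begin{enumerate}[(i)]
\item $\tau$ has one name in the cell $(r,s)$ and one name in row $r+1$;
\item $s=0$, and $\tau$ has both names in row $r+1$.
\end{enumerate}
In either case,
\begin{equation}
 \text{each name of a token lies in its candidate's cell or in the next row.}
 \label{eq:token}
\end{equation}
Let $Z(f)$ be the set of voters $\{x,y\}$ with $y\notin\tau$; note that $\tau\notin Z(f)$. Candidate $f$ has score $0$ on $Z(f)$, score $1$ at $\tau$, and score $2$ elsewhere. Its low set is $L(f)=Z(f)\cup\{\tau\}$.

Every low set has weight $42$. Indeed, among the voters containing $x$, the set $Z(f)$ omits one voter of weight $1$ in case (i), and two such voters in case (ii). In both cases, the omitted weight equals the weight of $\tau$.

\begin{lemma}[One common low voter]
\label{lem:overlap}
Let $f=(x,\tau)$ and $g=(y,\sigma)$ lie in different cells. Then $L(f)\cap L(g)$ consists of a single voter $\pi$, and at least one of $f,g$ has score $0$ at $\pi$. There is a candidate $h$ with token $\pi$ and $L(h)\cap(L(f)\cup L(g))=\{\pi\}$ such that:
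\begin{enumerate}[(a)]
\item if $f$ lies in row $r$ and $g$ in row $r+1$, then $h$ lies in the cell of $f$;
\item if both lie in row $r+1$, then $h$ lies in row $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
After possibly exchanging $f$ and $g$, we are in one of the two cases. Every voter in $Z(f)$ contains $x$ and every voter in $Z(g)$ contains $y$, so these sets can share only $\{x,y\}$.

\emph{Case (a).}
The token $\sigma$ has no name in row $r$, so $x\notin\sigma$. It has a name in row $r+2$, whereas $\tau$ has none. Hence $\sigma\notin L(f)$, and the only possible common low voters are $\{x,y\}$ and $\tau$.
\begin{itemize}
\item If $y\notin\tau$, then $\{x,y\}\in Z(f)\cap Z(g)$ and $\tau\notin Z(g)$. Thus $\pi=\{x,y\}$.
\item If $y\in\tau$, then $\{x,y\}\notin Z(f)$. The other name of $\tau$ lies outside the cell of $y$ and outside row $r+2$, so by \eqref{eq:token} it is not in $\sigma$. Thus $\tau\in Z(g)$ and $\pi=\tau$.
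\end{itemize}
In both situations, $y\in\pi$ and $g$ has score $0$ at $\pi$.

The cell of $x$ has three names, at most one of which is in $\tau$. Choose a name $x'\ne x$ in this cell with $x'\notin\tau$, and let $h=(x',\pi)$. This is a candidate, since $\pi$ either is of type (i) or equals the token of $f$, which has the same cell. Consider a voter in $Z(h)$. It does not contain $y$, because $y\in\pi$. It does not contain $x$, because $x$ and $x'$ share a cell. So it is not in $Z(f)\cup Z(g)$. It also differs from $\tau$ and $\sigma$, which do not contain $x'$.

\emph{Case (b).}
By \eqref{eq:token}, $y\notin\tau$ and $x\notin\sigma$. Hence $\pi=\{x,y\}$ lies in $Z(f)\cap Z(g)$, while $\tau\notin Z(g)$ and $\sigma\notin Z(f)$. Suppose that $\tau=\sigma$. A name of this token in row $r+1$ would lie in the cells of both $f$ and $g$. If there is no such name, both tokens are of type (ii), and both candidates lie in the cell $(r+1,0)$. Either alternative is impossible, so $\pi$ is the only common low voter.

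Choose a name $x'$ in the cell $(r,0)$, and let $h=(x',\pi)$, whose token is of type (ii). A voter in $Z(h)$ contains neither $x$ nor $y$, so it is not in $Z(f)\cup Z(g)$. It differs from $\tau$ and $\sigma$, which have no name in row $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
The candidates of $\mathcal E$ are those of $\mathcal A[\mathcal K_3]$. Its voters are the voters of $\mathcal M$, with total weight $9/10$, together with the voters of $\mathcal A[\mathcal K_3]$, with total weight $1/10$. A voter of $\mathcal M$ gives a candidate $(f,\varphi)$ the score of the cell of $f$.

If two candidates lie in the same cell, (M1) provides a candidate that covers them at weight at least $\frac9{10}\cdot\frac34=\frac23+\frac1{120}$.

Otherwise, apply Lemma~\ref{lem:overlap} to their first components $f$ and $g$. Let $\omega\ge1$ be the unnormalized weight of $\pi$. The yields for the resulting candidate $h$ are as follows.
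\begin{itemize}
\item At $\pi$, candidate $h$ has score $1$, both $f$ and $g$ have score at most $1$, and one of them has score $0$. The yield is $1$.
\item On the rest of $L(f)\cup L(g)$, of weight $2(42-\omega)$, candidate $h$ and exactly one of $f,g$ have score $2$. The yield is $1$.
\item On the rest of $L(h)$, of weight $42-\omega$, the yield is $0$.
\item Elsewhere, all three candidates have score $2$. The yield is $\alpha_2(\mathcal K_3)\ge2/3$.
\end{itemize}
The total weighted yield is at least
\[
 \omega+2(42-\omega)+\tfrac23\bigl(756-\omega-3(42-\omega)\bigr)=\tfrac23\cdot756+\tfrac\omega3.
\]
By Lemma~\ref{lem:composition}, some $(h,\varphi)$ covers the pair at weight at least $\frac23+\frac1{2268}$ within $\mathcal A[\mathcal K_3]$. By (M2) or (M3), the same candidate covers the pair at weight at least $\frac23$ within $\mathcal M$. Its total weight in $\mathcal E$ is at least $\frac23+\frac1{22680}$.
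\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ranked}(a) and (b)]
Part (a) follows from Proposition~\ref{prop:pairs} and Lemma~\ref{lem:strict}.

For part (b), let $\mathcal D$ have $k+3$ equally weighted voters. Its candidates are the sets of three voters, with score $1$ on the set and $0$ elsewhere. In a list of $k$ candidates, at most $k$ voters belong to three or more entries. Let $h$ consist of three other voters. In $\mathcal D[\mathcal E]$, each of them has yield at least $\alpha_2(\mathcal E)$. By Lemma~\ref{lem:composition},
\[
 \alpha_k(\mathcal D[\mathcal E])\ge\frac{3\alpha_2(\mathcal E)}{k+3}\ge\frac{2+1/7560}{k+3}.
\]
This exceeds $2/k$ when $k>45\,360$. Now apply Lemma~\ref{lem:strict}.
\end{proof}

\section{Discussion}

With additive utilities, the choice of the additional project decides whether the core is attainable. If it is the voter's most valuable project, a priceable outcome can be computed efficiently, with an extra $\varepsilon$ needed only for large budgets. If it must come from the proposal, the guarantee is attainable for groups with a common target, but not for all groups.

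Several questions remain. We do not know whether the $\varepsilon$ in Theorem~\ref{thm:compute}(a) can be removed in polynomial time, or whether FJR1 and the core up to one project can always be satisfied together. It is also open whether some constant number of proposed projects suffices for the core. Finally, our elections are very large and exceed the conjectured thresholds only slightly. They do not decide whether a Condorcet winning set of size four always exists.

\appendix

\section{Proof of Theorem~\ref{thm:ranked}(c)}
\label{app:three}

We turn the gain for pairs into a gain for triples by repeated composition. Let $\mathcal Q$ have eight equally weighted voters. Its candidates are the ordered pairs $(a,b)$ of distinct voters, with score $0$ at $a$, score $1$ at $b$, and score $2$ elsewhere. We call $a$ and $b$ the candidate's low voters.

\begin{lemma}
\label{lem:layer}
Suppose that $\alpha_2(\mathcal G)\ge\lambda\ge2/3$ and $\alpha_3(\mathcal G)\ge\mu$, where $0\le\mu\le1/2$. Then
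\[
 8\alpha_2(\mathcal Q[\mathcal G])\ge4+2\lambda,
 \qquad
 8\alpha_3(\mathcal Q[\mathcal G])\ge\min\Bigl\{1+3\lambda+2\mu,\ 2+\frac{13}{3}\mu\Bigr\}.
\]
\end{lemma}

\begin{proof}
For each list in $\mathcal Q$, we choose $h$ and bound the sum of the eight yields from below. Lemma~\ref{lem:composition} then gives the claim. Call a voter \emph{fresh} if she is low for no entry of the list.

\emph{Pairs.}
If the two low sets are disjoint, let $h$ be low on two fresh voters. Four voters have yield $1$ and two have yield at least $\lambda$, giving $4+2\lambda$.

If the entries share exactly one low voter $c$, let $h=(e,c)$ with $e$ fresh. The two other low voters have yield $1$. Voter $c$ and the four remaining fresh voters have yield at least $\lambda$, giving $2+5\lambda$.

If they share both low voters, then at one of these, say $c$, at most one entry has score $1$. Let $h=(e,c)$ with $e$ fresh. Both low voters have yield $1$, and five fresh voters have yield at least $\lambda$. This again gives $2+5\lambda$, which is at least $4+2\lambda$ because $\lambda\ge2/3$.

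\emph{Triples.}
Let $D\in\{2,\dots,6\}$ be the number of voters who are low for some entry.

If $D=2$, all three entries have the same low voters. At one of these, say $c$, at most one entry has score $1$. With $h=(e,c)$ and $e$ fresh, the sum of the yields is at least $2+5\mu$.

If $D\ge3$, let $h$ be low on two fresh voters. A voter who is low for exactly one entry has yield at least $\lambda$. A voter who is low for two or three entries has yield $1$. The remaining $6-D$ fresh voters have yield at least $\mu$. There are six incidences between entries and low voters, so for $D=3,4,5,6$ at most $1,3,4,6$ voters, respectively, are low for exactly one entry. The sums of the yields are therefore at least
\[
 2+\lambda+3\mu,\qquad1+3\lambda+2\mu,\qquad1+4\lambda+\mu,\qquad6\lambda.
\]
Since $\lambda\ge2/3$ and $0\le\mu\le1/2$, both $2+5\mu$ and $2+\lambda+3\mu$ are at least $2+13\mu/3$. The last two sums are at least $1+3\lambda+2\mu$.
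\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ranked}(c)]
Let $\mathcal G_0=\mathcal E$ and $\mathcal G_{\ell+1}=\mathcal Q[\mathcal G_\ell]$, and put $e_\ell=4^{-\ell}/22680$. Proposition~\ref{prop:pairs} and the first bound of Lemma~\ref{lem:layer} give $\alpha_2(\mathcal G_\ell)\ge2/3+e_\ell$ for all $\ell$.

Suppose that $d_\ell=1/2-\alpha_3(\mathcal G_\ell)$ is nonnegative for every $\ell$. The second bound of Lemma~\ref{lem:layer} gives
\[
 8d_{\ell+1}\le\max\Bigl\{2d_\ell-3e_\ell,\ \frac{13}{3}d_\ell-\frac16\Bigr\}.
\]
In particular, $d_{\ell+1}\le\frac{13}{24}d_\ell$, so $d_\ell\to0$. As $e_\ell\to0$ too, the first term attains the maximum for all sufficiently large $\ell$. For these $\ell$, dividing by $8e_{\ell+1}=2e_\ell$ gives
\[
 \frac{d_{\ell+1}}{e_{\ell+1}}\le\frac{d_\ell}{e_\ell}-\frac32.
\]
The ratio eventually becomes negative, a contradiction. Hence $\alpha_3(\mathcal G_\ell)>1/2$ for some $\ell$, and Lemma~\ref{lem:strict} gives a $(3,1/2)$-unstable election.
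\end{proof}

\end{document}
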